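\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sd}{\mathsf d}
\newcommand{\I}{\mathcal I}
\newcommand{\C}{\mathscr C}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\d}{\delta}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\begin{document}

\title{Discretization of the cube and the optimal scale of metric cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}
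\maketitle

\begin{abstract}
We determine the scale at which the metric cotype inequality of Mendel and Naor holds in general Banach spaces. Fix $q\in[2,\infty)$ and even integers $m_n$. Every Banach space of cotype $q$ satisfies the metric cotype $q$ inequality on the tori $\Z_{2m_n}^n$, with a constant independent of $n$, if and only if $\liminf_{n\to\infty}\log m_n/\log n>1/2$. The same condition characterizes when the grids $\{0,\ldots,m_n\}^n\subseteq\ell_\infty^n$ require distortion of order $n^{1/q}$ in every such space. The best previously known sufficient scale was $n^{1+1/q}$, and the smoothing and approximation schemes that gave it cannot go below $n^{1/2+1/q}$.

We also show that for $2\le q<p<\infty$ the $\vartheta$-snowflake of $\ell_p$ embeds into some Banach space of cotype $q$ exactly when $\vartheta(1/2-1/p)\le 1/2-1/q$, and that a Banach space that embeds quasisymmetrically into a space of cotype $2$ has cotype $q$ for every $q>2$.
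\end{abstract}

\section{Introduction}

For a metric space $\mathcal M$ and a Banach space $Y$, let $c_Y(\mathcal M)$ be the infimal distortion of a bi-Lipschitz embedding of $\mathcal M$ into $Y$. Bourgain's discretization theorem~\cite{Bou87} says that a sufficiently fine net in the unit ball of an $n$-dimensional normed space $X$ is almost as hard to embed into $Y$ as $X$ itself. Giladi, Naor and Schechtman~\cite{GNS12} improved the mesh for certain targets and asked how fine the net really has to be. Here we answer this question in a basic case, already studied in~\cite{Bou87}, in which $X=\ell_\infty^n$ and the obstruction to embedding is cotype.

A Banach space $Y\ne\{0\}$ has cotype $q\in[2,\infty)$ if there is a constant $C$ such that
$$
\sum_{j=1}^N\|y_j\|_Y^q\le C^q\,\E\Big\|\sum_{j=1}^N\sigma_jy_j\Big\|_Y^q
$$
for all $N\in\N$ and $y_1,\ldots,y_N\in Y$. Here and below $\sigma$ is uniform on $\{-1,1\}^N$. The least such $C$ is denoted $C_q(Y)$. A linear embedding of $\ell_\infty^n$ into $Y$ has distortion at least $n^{1/q}/C_q(Y)$, and $n^{1/q}$ is attained when $Y=\ell_q$. We want to know for which $m$ this lower bound is already visible on the grid $[m]_\infty^n=\{0,\ldots,m\}^n\subseteq\ell_\infty^n$. The problem is governed by the following quantity, which comes from the metric characterization of cotype by Mendel and Naor~\cite{MN08}.

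\begin{definition}[Metric cotype constant]
For $n\in\N$ and $m\in2\N$, let $\Gamma_q(Y;n,m)$ be the least $\Gamma$ such that every $f:\Z_{2m}^n\to Y$ satisfies
\begin{equation}\label{eq:cotype}
\Big(\sum_{j=1}^n\E\|f(x+me_j)-f(x)\|_Y^q\Big)^{1/q}\le\Gamma m\Big(\E\|f(x+\omega)-f(x)\|_Y^q\Big)^{1/q},
\end{equation}
where $x\in\Z_{2m}^n$ and $\omega\in\{-1,0,1\}^n$ are independent and uniform.
\end{definition}

The link with grids is the standard estimate
\begin{equation}\label{eq:grid}
c_Y([m]_\infty^n)\ge\frac{n^{1/q}}{2\Gamma_q(Y;n,m)}.
\end{equation}
To see it, compose an embedding of the grid with the map $x\mapsto(\mathrm{dist}(x_j,2m\Z))_{j=1}^n$ and apply~\eqref{eq:cotype}. This map is $1$-Lipschitz, and the shift by $me_j$ moves its $j$th coordinate by $m/2$ on average.

It was proved in~\cite{MN08} that if $Y$ has cotype $q$ then $\Gamma_q(Y;n,m)$ is bounded for $m$ of order $n^{2+1/q}$, and that $m$ cannot be of smaller order than $n^{1/q}$. The applications of~\eqref{eq:cotype} depend on the size of $m$, and finding its correct order is a central problem left open in~\cite{MN08}. Giladi, Mendel and Naor~\cite{GMN11} lowered the sufficient scale to $n^{1+1/q}$, which matches Bourgain's bound for grids~\cite{Bou87} and is, as far as we know, the best general estimate in the literature. They also proved that no ``smoothing and approximation scheme'' can go below $n^{1/2+1/q}$.

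The conjectured answer was $n^{1/q}$. It is correct for spaces of nontrivial type~\cite{MN08}, for $q$-barycentric metric spaces~\cite{EMN19}, and for $L_1$~\cite{CWX26}. However, the recent preprint~\cite{Univ26} constructs a Banach space of finite cotype that contains every separable metric space coarsely, and by~\cite{MN08} this rules out the conjecture in general. Our main result identifies the true threshold, which does not depend on $q$.

\begin{theorem}\label{thm:main}
Fix $q\in[2,\infty)$ and a sequence $\{m_n\}_{n=1}^\infty\subseteq2\N$. The following are equivalent.
\begin{enumerate}
\item Every Banach space $Y$ of cotype $q$ satisfies $\sup_n\Gamma_q(Y;n,m_n)<\infty$.
\item Every Banach space $Y$ of cotype $q$ satisfies $\inf_n n^{-1/q}c_Y([m_n]_\infty^n)>0$.
\item $\liminf_{n\to\infty}\frac{\log m_n}{\log n}>\frac12$.
\end{enumerate}
\end{theorem}

The implication $(1)\Rightarrow(2)$ is~\eqref{eq:grid}. The implications $(3)\Rightarrow(1)$ and $(2)\Rightarrow(3)$ follow, respectively, from the next two theorems. (For the finitely many $n$ not covered by Theorem~\ref{thm:upper}, use the bound $\Gamma_q(Y;n,m)\le4n^{1/q}$ from Lemma~\ref{lem:seminorm}.) The notation $\lesssim_q$ allows a constant factor depending only on $q$.

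\begin{theorem}\label{thm:upper}
Let $Y$ be a Banach space of cotype $q\in[2,\infty)$ and let $\e\in(0,1/2]$. For every $n\in\N$ and every even $m\ge n^{1/2+\e}$,
$$
\Gamma_q(Y;n,m)\le\frac{72}{\sqrt\e}\big(6C_q(Y)\big)^t,
$$
where $t=\lceil1/\e\rceil$. If $q>2$ then one may also take $t=\lceil\log(1/\e)/\log(q/2)\rceil$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $q\in[2,\infty)$ there are $\alpha>0$ and a separable Banach space $Y_q$ with $C_q(Y_q)\le200$ such that for all integers $n\ge2$ and $m\ge1$,
$$
c_{Y_q}([m]_\infty^n)\lesssim_q n^{1/q}\Big(\frac{\log L}{\log n}\Big)^\alpha,\qquad\text{where }L=\max\Big\{2,\frac m{\sqrt n}\Big\}.
$$
\end{theorem}

Thus the constant in Theorem~\ref{thm:upper} must tend to infinity as $\e\to0$. When $q>2$, the worst behavior in $n$ of $\Gamma_q(Y_q;n,m)$ at the scale $m\asymp n^{1/2+\e}$ lies between two powers of $1/\e$. When $q=2$ our bounds are a power and an exponential of $1/\e$, and we do not close this gap.

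These results translate directly to nets. A $\d$-net in the unit ball of $\ell_\infty^n$ contains a copy of $[\lfloor1/(2\d)\rfloor]_\infty^n$, and embeds into $[\lceil8/\d\rceil]_\infty^n$, in both cases with distortion at most $3$. So a mesh of $n^{-1/2-\e}$ forces distortion of order $n^{1/q}$ in every space of cotype $q$, while a mesh of $n^{-1/2-o(1)}$ does not.

The exponent $1/2$ also determines which snowflakes of $\ell_p$ are compatible with cotype $q$.

\begin{theorem}\label{thm:snow}
Let $2\le q<p<\infty$ and $\vartheta\in(0,1]$. The metric space $(\ell_p,\|x-y\|_p^\vartheta)$ admits a bi-Lipschitz embedding into some Banach space of cotype $q$ if and only if
\begin{equation}\label{eq:snow}
\vartheta\le\frac{1/2-1/q}{1/2-1/p}.
\end{equation}
\end{theorem}

For $p=4$ and $q=2$, the bound in~\cite{GMN11} is $\vartheta\le4/5$, and the schemes considered there cannot improve it beyond $2/3$. By Theorem~\ref{thm:snow} no positive $\vartheta$ is possible. More is true. An injection $\phi:X\to Y$ is quasisymmetric if there is an increasing homeomorphism $\eta$ of $[0,\infty)$ such that
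$$
\frac{\|\phi(x)-\phi(y)\|_Y}{\|\phi(x)-\phi(z)\|_Y}\le\eta\Big(\frac{\|x-y\|_X}{\|x-z\|_X}\Big)\qquad\text{whenever }x\ne z.
$$

\begin{corollary}\label{cor:qs}
If a Banach space $X$ admits a quasisymmetric embedding into a Banach space of cotype $2$, then $X$ has cotype $q$ for every $q>2$.
\end{corollary}

Naor~\cite{Nao12} proved this when the target also has nontrivial type. Corollary~\ref{cor:qs} removes that hypothesis, and it applies in particular to the trace class $S_1$. This answers the quasisymmetric part of~\cite[Question~1]{GMN11} for targets of cotype $2$.

\begin{remark}
Smoothing a discrete map before applying a linear inequality to its derivatives is the approach of~\cite{Bou87,MN08,GMN11,GNS12}. The schemes of~\cite{GMN11} use cotype once. We pass their barrier by using it several times, on nested blocks of coordinates, while keeping all the earlier smoothings in place. The proof of Theorem~\ref{thm:lower} uses classical Riesz products, the real interpolation method, and a weighted sum of norms in the spirit of~\cite{DFJP74}. We do not use~\cite{Univ26}, and we claim no novelty for the fact that finite cotype is compatible with a failure of~\eqref{eq:cotype} at the scale $n^{1/q}$. The point of Theorem~\ref{thm:lower} is that the failure persists at every scale $n^{1/2+o(1)}$.
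\end{remark}

\section{The strategy of the proof of Theorem~\ref{thm:upper}}\label{sec:strategy}

Fix $n\in\N$, $m\in2\N$ and a nonconstant $f:\Z_{2m}^n\to Y$. Write $C=C_q(Y)\ge1$, and normalize $f$ so that
\begin{equation}\label{eq:normalize}
\big(\E\|f(x+\omega)-f(x)\|_Y^q\big)^{1/q}=\tfrac18.
\end{equation}
We first replace $f$ by a symmetric object. Let $\mathsf G$ be the group of $n\times n$ signed permutation matrices. Let $z\in\Z_{2m}^n$, $y\in[0,1)^n$ and $U\in\mathsf G$ be independent and uniform. For a finite signed Borel measure $\mu$ on $\R^n$ define the seminorm
$$
\tn\mu=\Big(\E\Big\|\int_{\R^n}f\big(z+2\lfloor y+Ux\rfloor\big)\,d\mu(x)\Big\|_Y^q\Big)^{1/q},
$$
where integer parts are taken coordinatewise. Set $\sd(x)=\tn{\d_x-\d_0}$.

\begin{lemma}\label{lem:seminorm}
The seminorm $\tn\cdot$ has cotype $q$ with constant $C$. It is invariant under translations and under $\mathsf G$, and $\tn{\mu*\nu}\le\tn\mu$ for every probability measure $\nu$. Moreover, $\sd(x)\le\lceil\|x\|_\infty\rceil$ for all $x\in\R^n$, and the left hand side of~\eqref{eq:cotype} equals $n^{1/q}\sd(\frac m2e_1)$.
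\end{lemma}

Our goal is therefore to bound $\sd(\frac m2e_1)$ by a multiple of $m/n^{1/q}$. Let $g$ be a standard Gaussian variable, and for $v\in\R^n$ put
$$
\gamma_v=\E[\d_{gv}]\qquad\text{and}\qquad\gamma_v'=\E[g\,\d_{gv}].
$$
Differentiating the Gaussian density gives $(\d_{sv}-\d_0)*\gamma_v=\int_0^s\d_{rv}*\gamma_v'\,dr$. Hence, for every probability measure $\nu$ and every $s\ge0$,
\begin{equation}\label{eq:unsmooth}
\sd(sv)\le2\tn{\gamma_v*\nu-\d_0}+s\tn{\gamma_v'*\nu}.
\end{equation}
The last term is a derivative of a smoothed function, and cotype will make it small. The preceding term is the cost of smoothing. The difficulty is that the smoothing must have width about $\sqrt n$, and smoothing all the coordinates by that amount is too costly. We use instead a smoothing whose width increases as its support shrinks, so that the derivative bound at each stage controls the cost of the next stage.

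Fix $N_1,\ldots,N_t\in\N$ whose product is at most $n$. For $i\in\{0,\ldots,t\}$ write $P_i=N_1\cdots N_i$, with $P_0=1$, and define
$$
B_i=\{1,\ldots,P_t/P_i\},\qquad V_i=\big\{v\in\R^n:\ \mathrm{supp}(v)\subseteq B_i,\ \|v\|_\infty\le\sqrt{P_i}\big\}.
$$
Finally, let
\begin{equation}\label{eq:recursion}
\Lambda_i=2C^iP_i^{\frac12-\frac1q},\qquad E_0=2,\qquad E_i=3E_{i-1}+\Lambda_{i-1}\sqrt{2N_i\log(2N_i)}.
\end{equation}

\begin{lemma}\label{lem:induction}
For every $i\in\{0,\ldots,t\}$ and $v\in V_i$ there is a probability measure $\nu$, supported on vectors that vanish on $B_i$, such that
$$
\tn{\gamma_v'*\nu}\le\Lambda_i\qquad\text{and}\qquad\tn{\gamma_v*\nu-\d_0}\le E_i.
$$
Consequently, by~\eqref{eq:unsmooth}, $\sd(sv)\le2E_i+s\Lambda_i$ for all $s\ge0$.
\end{lemma}

Both lemmas are proved in Section~\ref{sec:lemmas}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Write $\Theta=\max_{1\le i\le t}P_i^{1/2}P_{i-1}^{-1/q}\ge1$. Solving~\eqref{eq:recursion} gives
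$$
E_t\le(3C)^t\big(2+\Theta\sqrt{2\log(2n)}\big)\le4(3C)^t\Theta\sqrt{\log(2n)}.
$$
Lemma~\ref{lem:induction} with $i=t$ and $v=\sqrt{P_t}e_1$ gives $\sd(\frac m2e_1)\le2E_t+C^tmP_t^{-1/q}$. By~\eqref{eq:normalize} and Lemma~\ref{lem:seminorm} it follows that
\begin{equation}\label{eq:general}
\Gamma_q(Y;n,m)\le8C^t\Big(\frac n{P_t}\Big)^{1/q}+64(3C)^t\,\frac{\Theta n^{1/q}\sqrt{\log(2n)}}m.
\end{equation}
It remains to choose $N_1,\ldots,N_t$. Let $\zeta_0=1$ and $\zeta_i=\max\{0,\frac2q\zeta_{i-1}-\e\}$. For $i\ge1$ we have both $\zeta_i\le\max\{0,1-i\e\}$ and $\zeta_i\le\max\{0,(2/q)^i-\e\}$. So $\zeta_t=0$ for either value of $t$ in the statement. Take $N_i=\lfloor n^{\zeta_{i-1}-\zeta_i}\rfloor$. Then $2^{-t}n^{1-\zeta_i}\le P_i\le n^{1-\zeta_i}$. Since $\zeta_{i-1}/q-\zeta_i/2\le\e/2$, we get
$$
\frac n{P_t}\le2^t\qquad\text{and}\qquad\Theta n^{1/q}\le2^tn^{\frac12+\frac\e2}\le2^tmn^{-\e/2}.
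$$
Substitute these bounds into~\eqref{eq:general} and use $n^{-\e}\log(2n)\le1/\e$.
\end{proof}

\section{Proof of Lemma~\ref{lem:seminorm} and Lemma~\ref{lem:induction}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:seminorm}]
The cotype inequality follows by applying that of $Y$ for each $(z,y,U)$ and integrating. Invariance under $\mathsf G$ is clear. For a translation by $x_0$, write $y+Ux_0=k+y'$ with $k\in\Z^n$ and $y'\in[0,1)^n$. Given $U$, the pair $(z+2k,y')$ has the same law as $(z,y)$. This proves translation invariance, and the assertion on convolutions follows by Minkowski's inequality. The formula for $\sd(\frac m2e_1)$ holds because $m/2$ is an integer.

For $v\in\Z^n$ let $\sd_0(v)=(\E\|f(z+Uv)-f(z)\|_Y^q)^{1/q}$. This function is subadditive and $\mathsf G$-invariant, and $\E\,\sd_0(\omega)^q=8^{-q}$. With probability at least $1/2$ the vector $\omega$ has at least $n/2$ nonzero entries. Hence some such vector $\omega^*$ satisfies $\sd_0(\omega^*)\le1/4$. If $v\in\{-1,0,1\}^n$ has at most $\lceil n/2\rceil$ nonzero entries, then $2v=U_1\omega^*+U_2\omega^*$ for some $U_1,U_2\in\mathsf G$. Splitting an arbitrary $v\in\{-1,0,1\}^n$ into two such vectors, we obtain $\sd_0(2v)\le1$.

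If $\|x\|_\infty\le1$ then $\lfloor y+x\rfloor\in\{-1,0,1\}^n$. Also, $\lfloor y+Ux\rfloor$ has the same law as $U\lfloor y+x\rfloor$. Therefore $\sd(x)^q=\E\,\sd_0(2\lfloor y+x\rfloor)^q\le1$. The bound for general $x$ follows by subadditivity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:induction}]
We argue by induction on $i$. For $i=0$ take $\nu=\d_0$. Since $\E g=0$ and $\sd(gv)\le1+|g|$, we have $\tn{\gamma_v'}\le\E[|g|\sd(gv)]\le2$ and $\tn{\gamma_v-\d_0}\le\E\,\sd(gv)\le2$.

Suppose that the lemma holds for $i-1$. Write $N=N_i$ and fix $v\in V_i$. Split $B_{i-1}$ into $N$ consecutive blocks of equal length, the first of which is $B_i$. Let $v_1=v,v_2,\ldots,v_N$ be the copies of $v$ in these blocks. For $\sigma\in\{-1,1\}^N$ we have
$$
v^\sigma=\frac1{\sqrt N}\sum_{b=1}^N\sigma_bv_b\in V_{i-1}.
$$
Let $\nu^\circ$ be the measure that the inductive hypothesis provides for $v^{(1,\ldots,1)}$. It is fixed by every element of $\mathsf G$ that acts only on the coordinates in $B_{i-1}$. So the \emph{same} measure satisfies, for every $\sigma$,
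\begin{equation}\label{eq:all signs}
\tn{\gamma_{v^\sigma}'*\nu^\circ}\le\Lambda_{i-1}\qquad\text{and}\qquad\tn{\gamma_{v^\sigma}*\nu^\circ-\d_0}\le E_{i-1}.
\end{equation}

Let $g_1,\ldots,g_N$ be independent standard Gaussians. Put
$$
W=\sum_{b=1}^Ng_bv_b,\qquad\mu_b=\E[g_b\d_W]*\nu^\circ,\qquad\nu=\gamma_{v_2}*\cdots*\gamma_{v_N}*\nu^\circ.
$$
Then $\nu$ is supported on vectors that vanish on $B_i$, and $\mu_1=\gamma_v'*\nu$. For fixed $\sigma$, the variable $g^\sigma=N^{-1/2}\sum_b\sigma_bg_b$ is a standard Gaussian, and $W^\sigma=W-g^\sigma v^\sigma$ is independent of it. Writing $\lambda^\sigma$ for the law of $W^\sigma$, we get
$$
\sum_{b=1}^N\sigma_b\mu_b=\sqrt N\,\gamma_{v^\sigma}'*\nu^\circ*\lambda^\sigma.
$$
By~\eqref{eq:all signs}, this measure has seminorm at most $\sqrt N\Lambda_{i-1}$. Permuting the blocks shows that $\tn{\mu_b}$ does not depend on $b$. The cotype inequality now gives
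$$
\tn{\gamma_v'*\nu}=\tn{\mu_1}\le CN^{\frac12-\frac1q}\Lambda_{i-1}=\Lambda_i.
$$

For the second estimate take $\sigma=(1,\ldots,1)$. Then $\gamma_v*\nu=\gamma_{v^\sigma}*\nu^\circ*\lambda^\sigma$, so~\eqref{eq:all signs} gives
$$
\tn{\gamma_v*\nu-\d_0}\le E_{i-1}+\E\,\sd(W^\sigma).
$$
Here $W^\sigma=\sum_b(g_b-\bar g)v_b$, where $\bar g=\frac1N\sum_bg_b$. Thus $W^\sigma\in sV_{i-1}$ with $s=\sqrt N\max_b|g_b-\bar g|$, and the inductive hypothesis gives $\sd(W^\sigma)\le2E_{i-1}+s\Lambda_{i-1}$. Each $g_b-\bar g$ is a centered Gaussian of variance at most $1$, so $\E s\le\sqrt{2N\log(2N)}$. By~\eqref{eq:recursion} this completes the induction.
\end{proof}

\section{The strategy of the proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We will define a norm on measures on $\R^n$ by duality with test functions, and embed the grid by $x\mapsto\d_x$. The tests that separate points depend on one coordinate, up to a cutoff near a center. Cotype forces us to admit further tests, built from random sums of the given ones. Because of the cutoff, these are close to tests that depend on polynomially more coordinates and centers. So for many rounds the tests remain much less sensitive to a step of $\ell_\infty$-length $1$ than the norm of $\ell_q^n$ is. We give the rounds geometrically decreasing weights, and end with a norm that has cotype $q$ by itself.

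In what follows measures are finitely supported, and $\mu_\sigma=\sum_{j=1}^N\sigma_j\mu_j$. Write $\theta=1-2/q\in[0,1)$. For a bounded nondecreasing $\varphi:(0,\infty)\to[0,\infty)$ that vanishes near $0$, set
$$
\I[\varphi]=\theta\int_0^\infty\frac{\varphi(\lambda)}{\lambda^{1+\theta}}\,d\lambda\quad\text{if }q>2,\qquad\qquad\I[\varphi]=\lim_{\lambda\to\infty}\varphi(\lambda)\quad\text{if }q=2.
$$
This functional is additive and monotone, and for $b>0$ it satisfies
\begin{equation}\label{eq:I}
\I[\varphi(b\,\cdot)]=b^\theta\I[\varphi],\qquad\I[\mathbf 1_{[1,\infty)}]=1,\qquad\I\big[\min\{b,\cdot\}\mathbf 1_{[1,\infty)}\big]\le\tfrac q2b^{2/q}.
\end{equation}

Let $\xi\in[-1,1]^n$ have independent coordinates with density $\cos^2(\pi s/2)$. The logarithmic derivative of this density has mean $0$ and variance $\pi^2$. So the derivative of the density of $\xi$ in a direction $v$ has $L_1$ norm at most $\pi\|v\|_2$, and every bounded measurable $h$ satisfies
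\begin{equation}\label{eq:fisher}
|\E h(x+v+\xi)-\E h(x+\xi)|\le\pi\|v\|_2\sup|h|.
\end{equation}

The next lemma records the properties of Riesz products that we need.

\begin{lemma}\label{lem:riesz}
Let $g_1,\ldots,g_N$ be real functions on a metric space $(\mathcal Z,d)$. Suppose that $\eta,\kappa>0$ satisfy $\sum_jg_j(z)^2\le\eta^2$ and $\sum_j|g_j(z)-g_j(z')|\le\kappa d(z,z')$ for all $z,z'\in\mathcal Z$. Define
$$
R_\sigma=\frac1{\sqrt e}\,\mathrm{Im}\prod_{j=1}^N\Big(1+\sqrt{-1}\,\frac{\sigma_jg_j}\eta\Big).
$$
Then $|R_\sigma|\le1$, the function $R_\sigma$ is $(\kappa/\eta)$-Lipschitz, and $g_j=\sqrt e\,\eta\,\E[\sigma_jR_\sigma]$. Hence, for every linear operator $\sP$ and all measures $\mu_1,\ldots,\mu_N$,
\begin{equation}\label{eq:riesz}
\sum_{j=1}^N\int\sP g_j\,d\mu_j=\sqrt e\,\eta\,\E\int\sP R_\sigma\,d\mu_\sigma.
\end{equation}
\end{lemma}

\begin{proof}
On the Euclidean unit ball of $\R^N$, the polynomial $\prod_j(1+\sqrt{-1}\,\sigma_js_j)$ and its first partial derivatives have modulus at most $\sqrt e$. This gives the first two assertions. The third follows by expanding the product.
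\end{proof}

We now fix parameters. Let $M=L\sqrt n\ge m$ and $a=\lceil q\rceil$, and let $T$ be the largest integer with $(24a^3)^T\le\log n/\log L$. Put $\alpha=\log2/\log(24a^3)$, so that
\begin{equation}\label{eq:T}
2^{-T}\le2\Big(\frac{\log L}{\log n}\Big)^\alpha.
\end{equation}
Assume for now that $T\ge1$. For $s\in\{1,\ldots,T\}$ define
$$
Q_0=2^T\lceil L\rceil,\qquad Q_s=Q_{s-1}^{7a^3},\qquad u_s=\frac M{Q_{s-1}^{3a^2}},\qquad p_s=\Big(\frac{u_s}{MQ_{s-1}}\Big)^q.
$$
Since $\log Q_0\le(T+2)\log L\le3^T\log L$, the choice of $T$ ensures that
\begin{equation}\label{eq:QT}
2^{qT}Q_T\le Q_0^{(8a^3)^T}\le n.
\end{equation}

Let $A_s$ be a random subset of $\{1,\ldots,n\}$ that contains each element independently with probability $p_s$. Let $\xi_0,\ldots,\xi_T$ be copies of $\xi$. All these objects are independent. For $x\in\R^n$ write
$$
A=(A_1,\ldots,A_T),\qquad Z_s(x)=\mathbf 1_{A_s}\cdot\Big(\frac x{u_s}+\xi_s\Big)\in\R^n,\qquad Z(x)=(Z_1(x),\ldots,Z_T(x)).
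$$
A \emph{$\lambda$-test} is a function $h(A,\zeta,z)\in[-1,1]$, defined for every value of $A$, every $\zeta\in\R^n$ and every $z=(z_1,\ldots,z_T)\in(\R^n)^T$, which for each $A$ is $\lambda$-Lipschitz in $(\zeta,z)$ with respect to the $\ell_\infty$ norm. It gives rise to two functions on $\R^n$:
$$
\sP h(x)=\E\,h\Big(A,\frac xM+\xi_0,Z(x)\Big),\qquad\sP_*h(x)=\E\,h\Big(A,\frac xM,Z(x)\Big).
$$
For $y\in\R^n$ let
$$
D_y(A,z)=\max_{1\le s\le T}\max_{i\in A_s}\Big|z_{s,i}-\frac{y_i}{u_s}\Big|,
$$
where an empty maximum is $0$. A test $h$ has \emph{complexity at most $Q$} if there are sets $S\subseteq\{1,\ldots,n\}$ and $\C\subseteq\R^n$, each of size at most $Q$, with the following two properties.
\begin{itemize}
\item $h$ depends on $\zeta$ only through the coordinates in $S$.
\item $h(A,\zeta,z)=0$ unless $D_y(A,z)\le Q$ for some $y\in\C$.
\end{itemize}

For $\lambda\ge1$ and $0\le t<T$, let $\sN_t(\mu;\lambda)$ be the supremum of $\int\sP h\,d\mu$ over the $\lambda$-tests of complexity at most $Q_t$. Let $\sN_T(\mu;\lambda)$ and $\sN_*(\mu;\lambda)$ be the suprema of $\int\sP h\,d\mu$ and of $\int\sP_*h\,d\mu$, respectively, over all $\lambda$-tests. For $\lambda<1$ set all these quantities to $0$. Define
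$$
\sN_t(\mu)=\I[\sN_t(\mu;\cdot)],\qquad\sN_*(\mu)=\I[\sN_*(\mu;\cdot)],\qquad\sN(\mu)=\sum_{t=0}^T\frac{\sN_t(\mu)}{2^t}+\frac{\sN_*(\mu)}{Q_0}.
$$
These are translation invariant seminorms, because each class of tests is stable under the shifts of $\zeta$ and $z$ that a translation of $x$ induces.

The seminorms $\sN_T$ and $\sN_*$ have cotype $q$. Indeed, let $w=(w_1,\ldots,w_N)$ be a probability vector with positive entries, and let $h_j$ be a $\lambda\sqrt{w_j}$-test. Lemma~\ref{lem:riesz} applies for each $A$ to $g_j=\sqrt{w_j}h_j$, with $\eta=1$ and $\kappa=\lambda$. It gives
$$
\sum_j\sqrt{w_j}\,\sN_T(\mu_j;\lambda\sqrt{w_j})\le\sqrt e\,\E\,\sN_T(\mu_\sigma;\lambda).
$$
Apply $\I$ to both sides. As $(1+\theta)/2=1-1/q$, the left hand side becomes $\sum_jw_j^{1-1/q}\sN_T(\mu_j)$. Taking the supremum over $w$, we obtain
\begin{equation}\label{eq:true cotype}
\Big(\sum_{j=1}^N\sN_T(\mu_j)^q\Big)^{1/q}\le\sqrt e\,\E\,\sN_T(\mu_\sigma).
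\end{equation}
The same argument applies to $\sN_*$. The key step, proved in Section~\ref{sec:key}, is a substitute for~\eqref{eq:true cotype} at the remaining levels.

\begin{lemma}\label{lem:key}
For every $t\in\{1,\ldots,T\}$ and all $\mu_1,\ldots,\mu_N$,
$$
\Big(\sum_{j=1}^N\sN_{t-1}(\mu_j)^q\Big)^{1/q}\le5\,\E\,\sN_t(\mu_\sigma)+\frac{90}{Q_0}\,\E\,\sN_*(\mu_\sigma).
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Multiply the inequality of Lemma~\ref{lem:key} by $2^{1-t}$ and sum over $t$. Together with~\eqref{eq:true cotype}, its analogue for $\sN_*$, and the triangle inequality in $\ell_q^N$, this gives
$$
\Big(\sum_j\sN(\mu_j)^q\Big)^{1/q}\le200\,\E\,\sN(\mu_\sigma).
$$
So $\sN$ has cotype $q$ with constant at most $200$.

Let $\|v\|_\infty\le1$ and let $h$ be a $\lambda$-test. To estimate $\sP h(v)-\sP h(0)$, change the arguments $\zeta,z_1,\ldots,z_T$ one at a time, and use both~\eqref{eq:fisher} and the Lipschitz condition. By Jensen's inequality, the argument $z_s$ contributes at most $\min\{\pi\sqrt{p_sn},\lambda\}/u_s$. If $h$ depends on $k$ coordinates of $\zeta$, then $\zeta$ contributes at most $\min\{\pi\sqrt k,\lambda\}/M$. For $\sP_*$ the last bound is replaced by $\min\{2M,\lambda\}/M$. Since $\sum_s1/Q_{s-1}\le2/Q_0$, it follows from~\eqref{eq:I} that
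$$
\sN(\d_v-\d_0)\lesssim_q\sum_{s=1}^T\frac{(p_sn)^{1/q}}{u_s}+\frac{Q_T^{1/q}}M+\frac{n^{1/q}}{2^TM}+\frac{M^{2/q}}{Q_0M}\lesssim_q\frac{n^{1/q}}{2^TM}.
$$
In the last step we used~\eqref{eq:QT} and $M^{2/q}\le Ln^{1/q}$. By subadditivity,
\begin{equation}\label{eq:expansion}
\forall\,v\in\Z^n,\qquad\sN(\d_v-\d_0)\lesssim_q\frac{n^{1/q}}{2^TM}\|v\|_\infty.
\end{equation}

Suppose next that $|v_i|\ge3M$ for some $i$. The function
$$
h(A,\zeta,z)=\min\Big\{1,\big(2-\max\{|\zeta_i|,D_0(A,z)\}\big)_+\Big\}
$$
is a $1$-test of complexity at most $2\le Q_0$, with $\sP h(0)=1$ and $\sP h(v)=0$. Hence $\sN(\d_v-\d_0)\ge1$. If instead $0<\|v\|_\infty\le M$, apply this to $kv$, where $k=\lceil3M/\|v\|_\infty\rceil$. Subadditivity then gives
\begin{equation}\label{eq:contraction}
\sN(\d_v-\d_0)\ge\frac1k\ge\frac{\|v\|_\infty}{4M}.
\end{equation}

By~\eqref{eq:expansion} and~\eqref{eq:contraction}, the map $x\mapsto\d_x$ embeds $[m]_\infty^n$ with distortion $\lesssim_q2^{-T}n^{1/q}$ into a finite dimensional space whose cotype $q$ constant is at most $200$. This space is the span of the point masses of the grid, modulo the kernel of $\sN$. If $T<1$ then the identity map into $\ell_q^n$ gives the same bound. Let $Y_q$ be the $\ell_q$-sum of all these spaces, over all $n$ and $m$, and recall~\eqref{eq:T}.
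\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Fix $t$ and write
$$
Q=Q_{t-1},\qquad u=u_t,\qquad p=p_t,\qquad\rho=\frac uM=Q^{-3a^2},\qquad r=Q^a,\qquad B=rQ.
$$
Fix also $\lambda>0$ and a probability vector $w$ with positive entries, and put $\lambda_j=\lambda\sqrt{w_j}$. We will show that
\begin{multline}\label{eq:goal}
\sum_j\sqrt{w_j}\,\sN_{t-1}(\mu_j;\lambda_j)\\
\le\sqrt e\,\E\Big[\sN_t(\mu_\sigma;3\lambda)+\frac{\sN_*(\mu_\sigma;3\lambda\sqrt r)}{\sqrt r}+50B^3\rho\,\sN_*(\mu_\sigma;\lambda/\rho)\Big].
\end{multline}
When $\I$ is applied to~\eqref{eq:goal}, the three terms in brackets acquire coefficients at most $3$, $3r^{-1/q}\le3/Q$ and $50B^3\rho^{2/q}\le50/Q$. The lemma then follows by taking the supremum over $w$, as in~\eqref{eq:true cotype}.

We may assume that $\lambda\ge1$. If $\lambda_j\ge1$, let $h_j$ be a $\lambda_j$-test of complexity at most $Q$, with associated sets $S_j$ and $\C_j$. Otherwise let $h_j=0$ and $S_j=\C_j=\varnothing$. Indices of the second kind contribute nothing below, so we will use $\lambda_j\ge1$ freely. It suffices to bound $\sum_j\sqrt{w_j}\int\sP h_j\,d\mu_j$ by the right hand side of~\eqref{eq:goal}.

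We first select the coordinates and the centers. Let $\tau=p\rho^2$ and
$$
S=\Big\{i:\ \sum_{j:\,i\in S_j}w_j>\tau\Big\}.
$$
Then $|S|\le Q/\tau\le Q^{3a^3+6a^2+a+1}\le Q_t$. Sample $r$ indices independently according to $w$, and independently of all the other random objects. Let $y_1,y_2,\ldots$ enumerate the union of the corresponding sets $\C_j$. There are at most $B$ such points. Define functions of $(A,z)$ by
$$
\psi_b=\Big(1-\frac{(D_{y_b}-Q)_+}B\Big)_+,\qquad\chi_b=\psi_b\prod_{b'<b}(1-\psi_{b'})\quad(b\ge1),\qquad\chi_0=\prod_{b\ge1}(1-\psi_b).
$$
The sequence $(\chi_b)_{b\ge0}$ is the law of the first success in independent trials with success probabilities $\psi_b$. Each $\psi_b$ is $(1/B)$-Lipschitz in $z$, so coupling the trials gives
\begin{equation}\label{eq:partition}
\sum_{b\ge0}\chi_b=1\qquad\text{and}\qquad\sum_{b\ge0}|\chi_b(A,z)-\chi_b(A,z')|\le2\|z-z'\|_\infty.
\end{equation}
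For $b\ge1$, the function $\chi_b$ vanishes unless $D_{y_b}\le2B$.

Near a center we freeze the coordinates outside $S$. For $y,\zeta\in\R^n$, let $\zeta^y$ agree with $\zeta$ on $S$ and with $y/M$ off $S$. Define
\begin{gather*}
H_j(A,\zeta,z)=\E\,h_j(A,\zeta+\xi,z),\qquad h_j^y(A,\zeta,z)=\E\,h_j(A,\zeta^y+\mathbf 1_{S^c}\cdot\xi,z),\\
h_j'=\sum_{b\ge1}\chi_bh_j^{y_b},\qquad\Delta_j^y(A,\zeta,z)=H_j(A,\zeta,z)-H_j(A,\zeta^y,z),
\end{gather*}
where the expectations are over $\xi$ only. Since the coordinates of $\xi$ are independent, every outcome of the sampling satisfies
\begin{equation}\label{eq:decomposition}
\sP h_j=\sP h_j'+\sP_*(\chi_0H_j)+\sP_*\Big(\sum_{b\ge1}\chi_b\Delta_j^{y_b}\Big).
\end{equation}
We average~\eqref{eq:decomposition} over the sampling. Its three terms will give the three terms of~\eqref{eq:goal}.

\medskip\noindent\emph{The first term.} Fix an outcome of the sampling. By~\eqref{eq:partition}, $h_j'$ is a $3\lambda_j$-test. All the functions $h_j'$ depend on $\zeta$ only through $S$, and they vanish unless $D_{y_b}\le2B\le Q_t$ for some $b$. Apply Lemma~\ref{lem:riesz} to $\sqrt{w_j}h_j'$ with $\eta=1$ and $\kappa=3\lambda$. The Riesz products inherit these two properties, so they are $3\lambda$-tests of complexity at most $Q_t$. By~\eqref{eq:riesz},
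$$
\sum_j\sqrt{w_j}\int\sP h_j'\,d\mu_j\le\sqrt e\,\E\,\sN_t(\mu_\sigma;3\lambda).
$$

\medskip\noindent\emph{The second term.} Let $\bar\chi_0$ be the average of $\chi_0$ over the sampling. Fix $(A,z)$, and let $\varpi$ be the total weight of the indices $j$ for which $D_y(A,z)\le Q$ for some $y\in\C_j$. For all other indices $H_j(A,\cdot,z)=0$. If one of the former indices is sampled, then $\chi_0(A,z)=0$. Therefore
$$
\sum_jw_j(\bar\chi_0H_j)^2\le\varpi(1-\varpi)^r\le\frac1r.
$$
Moreover, $\bar\chi_0H_j$ is $3\lambda_j$-Lipschitz. Lemma~\ref{lem:riesz}, with $\eta=1/\sqrt r$ and $\kappa=3\lambda$, gives
$$
\sum_j\sqrt{w_j}\int\sP_*(\bar\chi_0H_j)\,d\mu_j\le\frac{\sqrt e}{\sqrt r}\,\E\,\sN_*(\mu_\sigma;3\lambda\sqrt r).
$$

\medskip\noindent\emph{The third term.} This term becomes small only after averaging over $A_t$. Define $g_j(A,x/M,z)$ as follows. In the expression $\sum_{b\ge1}\chi_b(A,z)\Delta_j^{y_b}(A,x/M,z)$, replace $(A_t,z_t)$ by the random pair $(A_t,Z_t(x))$, and take the expectation over this pair and over the sampling. Then $g_j$ does not depend on $(A_t,z_t)$, and $\sP_*g_j$ is the average of the third term of~\eqref{eq:decomposition}.

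For $x,y\in\R^n$ write
$$
\beta_j(x,y)=\min\Big\{1,\frac{\|\mathbf 1_{S_j\setminus S}\cdot(x-y)\|_2}M\Big\},\qquad F(x,y)=\{i:\ |x_i-y_i|>4Bu\}.
$$
Apply~\eqref{eq:fisher} to $h_j(A,\cdot,z)$ and to $h_j(A,\cdot,z)-h_j(A,\cdot,z')$, as functions of the coordinates in $S_j$. This gives
\begin{equation}\label{eq:Delta}
\begin{aligned}
|\Delta_j^y(A,x/M,z)|&\le\pi\beta_j(x,y),\\
|\Delta_j^y(A,x/M,z)-\Delta_j^y(A,x/M,z')|&\le\pi\beta_j(x,y)\lambda_j\|z-z'\|_\infty.
\end{aligned}
\end{equation}

If $S_j\setminus S$ is disjoint from $F=F(x,y)$, then $\beta_j^2\le16B^3\rho^2$. By the definition of $S$, the remaining indices $j$ have total weight at most $\tau|F|$. Let $\mathcal E(x,y)$ be the event $A_t\cap F=\varnothing$. Its probability is $(1-p)^{|F|}$, and $|F|(1-p)^{|F|}\le1/p$. Hence
\begin{equation}\label{eq:average}
\Pr[\mathcal E(x,y)]\sum_jw_j\beta_j(x,y)^2\le16B^3\rho^2+\frac\tau p\le17B^3\rho^2.
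\end{equation}
The role of this event is explained by the implication
\begin{equation}\label{eq:event}
\|x'-x\|_\infty\le u,\quad z_t=Z_t(x'),\quad\chi_b(A,z)\ne0\quad\Longrightarrow\quad\mathcal E(x,y_b).
\end{equation}
Indeed, under these assumptions every $i\in A_t$ satisfies $|x_i-(y_b)_i|\le(2B+2)u\le4Bu$.

There are at most $B$ centers, and they are independent of $A_t$. Jensen's inequality and \eqref{eq:Delta}--\eqref{eq:event} therefore give
\begin{equation}\label{eq:small}
\sum_jw_jg_j^2\le\pi^2B\cdot17B^3\rho^2\le(50B^3\rho)^2.
\end{equation}

We turn to the Lipschitz estimate. Let $d=\|x-x'\|_\infty\le u$. Let $z,z'$ agree except in the $t$th slot, where they equal $Z_t(x)$ and $Z_t(x')$. Then $\|z-z'\|_\infty\le d/u$. Suppressing $A$, we obtain from~\eqref{eq:partition}, \eqref{eq:Delta} and~\eqref{eq:event} that for every $b\ge1$,
$$
\big|\chi_b(z)\Delta_j^{y_b}(x/M,z)-\chi_b(z')\Delta_j^{y_b}(x/M,z')\big|\le3\pi\lambda_j\beta_j(x,y_b)\frac du\,\mathbf 1_{\mathcal E(x,y_b)}.
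$$
Also, $\Delta_j^y$ is $2\lambda_j$-Lipschitz, so replacing $x/M$ by $x'/M$ changes $\sum_{b\ge1}\chi_b(z')\Delta_j^{y_b}(x/M,z')$ by at most $2\lambda_jd/M$. By Cauchy--Schwarz and~\eqref{eq:average},
$$
\Pr[\mathcal E(x,y)]\sum_jw_j\beta_j(x,y)\le\sqrt{17}B^{3/2}\rho.
$$
Since $\rho/u=1/M$, we conclude that
$$
\sum_j\sqrt{w_j}\,\big|g_j(A,x/M,\cdot)-g_j(A,x'/M,\cdot)\big|\le\big(3\pi\sqrt{17}B^{5/2}+2\big)\frac{\lambda d}M\le41B^3\lambda\frac dM.
$$
By subdividing segments, this holds for all $x,x'$. As a function of the variables $z_s$ with $s\ne t$, each $g_j$ is $6\lambda_j$-Lipschitz, by~\eqref{eq:partition} and the bound $|\Delta_j^y|\le2$.

Together with~\eqref{eq:small}, this shows that the functions $\sqrt{w_j}g_j$ satisfy the hypotheses of Lemma~\ref{lem:riesz} with $\eta=50B^3\rho$ and $\kappa=50B^3\lambda$. Thus
$$
\sum_j\sqrt{w_j}\int\sP_*g_j\,d\mu_j\le50\sqrt e\,B^3\rho\,\E\,\sN_*(\mu_\sigma;\lambda/\rho).
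$$
This proves~\eqref{eq:goal}, and with it Lemma~\ref{lem:key}.\qed

\section{Proof of Theorem~\ref{thm:snow} and Corollary~\ref{cor:qs}}

The nonembeddability assertions follow from Theorem~\ref{thm:upper} by the argument of~\cite{Nao12}, which we state in the form that we need.

\begin{lemma}\label{lem:qs}
Let $p\in(2,\infty]$, and let $X$ be a Banach space into which every $\ell_p^n$ embeds linearly with distortion at most $2$. Let $Y$ have cotype $q$. Suppose that $K>0$, $\vartheta\in(0,1]$ and an injection $\phi:X\to Y$ satisfy
$$
\|\phi(x)-\phi(y)\|_Y\le K\Big(\frac{\|x-y\|_X}{\|x-z\|_X}\Big)^\vartheta\|\phi(x)-\phi(z)\|_Y
$$
whenever $x\ne z$ and $\|x-y\|_X\le\|x-z\|_X$. Then~\eqref{eq:snow} holds.
\end{lemma}

\begin{proof}
Fix $\e\in(0,1/2]$, take $n$ large, and let $m$ be the least even integer with $m\ge n^{1/2+\e}$. Define $\Psi:\Z_{2m}^n\to\ell_p^{2n}$ by
$$
\Psi(x)=\big(m\cos(\pi x_j/m),\,m\sin(\pi x_j/m)\big)_{j=1}^n.
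$$
Then $\|\Psi(x+\omega)-\Psi(x)\|_p\le\pi n^{1/p}$ and $\|\Psi(x+me_j)-\Psi(x)\|_p\ge\sqrt2m$. Let $f$ be the composition of $\Psi$, the embedding into $X$, and $\phi$. For all $x$, $\omega$ and $j$,
$$
\|f(x+\omega)-f(x)\|_Y\le K\Big(\frac{5n^{1/p}}m\Big)^\vartheta\|f(x+me_j)-f(x)\|_Y.
$$
Average the $q$th powers and use~\eqref{eq:cotype} to get $n^{1/q}\le Km\,\Gamma_q(Y;n,m)(5n^{1/p}/m)^\vartheta$. By Theorem~\ref{thm:upper}, letting $n\to\infty$ yields $1/q-\vartheta/p\le(1-\vartheta)(1/2+\e)$. Now let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qs}]
Suppose that $p=\inf\{q:\ X\text{ has cotype }q\}\in(2,\infty]$. By the Maurey--Pisier theorem~\cite{MP76}, every $\ell_p^n$ embeds linearly into $X$ with distortion at most $2$. A quasisymmetric embedding of a connected space admits a modulus of the form $\eta(s)=K\max\{s^\vartheta,s^{1/\vartheta}\}$ with $\vartheta\in(0,1]$; see~\cite[Theorem~11.3]{Hei01}. Lemma~\ref{lem:qs} with $q=2$ gives $\vartheta\le0$, a contradiction.
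\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:snow}]
The necessity of~\eqref{eq:snow} is a special case of Lemma~\ref{lem:qs}. For sufficiency we may decrease $q$, and so assume that equality holds in~\eqref{eq:snow}. Then $q>2$ and $\vartheta=\theta/\gamma$, where $\theta=1-2/q$ and $\gamma=1-2/p>\theta$. Implicit constants below depend only on $p$ and $q$.

For a measure $\mu$ on $\R^n$ and $\lambda\ge1$, let $\sN(\mu;\lambda)$ be the supremum of $\int\E h(x+\xi)\,d\mu(x)$ over the $\lambda$-Lipschitz functions $h:\ell_\infty^n\to[-1,1]$. Set $\sN(\mu;\lambda)=0$ for $\lambda<1$, and $\sN(\mu)=\I[\sN(\mu;\cdot)]$. This seminorm is translation invariant, and the proof of~\eqref{eq:true cotype} shows that it has cotype $q$ with constant $\sqrt e$.

Let $s\in(0,1]$ and $k(s)=\lceil(8/s)^{2/\gamma}\rceil$. Write $v_1^*\ge v_2^*\ge\cdots$ for the absolute values of the coordinates of $v\in\R^n$. We claim that
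\begin{equation}\label{eq:profile}
v_k^*\le sk^{-1/p}\ \text{ for all }k\quad\text{and}\quad v_{k(s)}^*\ge\tfrac s2k(s)^{-1/p}\quad\Longrightarrow\quad\sN(\d_v-\d_0)\asymp s^\vartheta.
\end{equation}
For the upper bound, fix $\lambda\ge1$. The $\lfloor\lambda^2\rfloor$ largest coordinates of $v$ have $\ell_2$ norm $\lesssim s\lambda^\gamma$, and the others are at most $s\lambda^{-2/p}$ in absolute value. Use~\eqref{eq:fisher} for the former and the Lipschitz condition for the latter. This gives $\sN(\d_v-\d_0;\lambda)\lesssim\min\{1,s\lambda^\gamma\}$, and integration gives $\sN(\d_v-\d_0)\lesssim s^{\theta/\gamma}$.

For the lower bound, let $k=k(s)$ and $\ell(x)=k^{-1/2}\sum_i\mathrm{sign}(v_i)x_i$, where the sum is over the $k$ largest coordinates of $v$. Then $\ell(v)\ge4$ and $\E|\ell(\xi)|\le1$. The function $h=\min\{1,|\ell|/4\}$ is $\sqrt k$-Lipschitz and satisfies $\E h(v+\xi)-\E h(\xi)\ge1/2$. Hence $\sN(\d_v-\d_0)\ge\frac12k^{-\theta/2}\gtrsim s^{\theta/\gamma}$, which proves~\eqref{eq:profile}.

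Now let $\mathcal F$ be a finite subset of $\ell_p^d$. After rescaling, every nonzero distance $s$ in $\mathcal F$ satisfies $s\le1$ and $k(s)\ge d$. Take an integer $K$ that exceeds all these numbers $k(s)$, and define $J:\R^d\to\R^{dK}$ by $Jx=(x_il^{-1/p})_{i\le d,\,l\le K}$. The number of coordinates of $Jx$ with absolute value at least $b>0$ is
$$
\sum_{i=1}^d\min\big\{K,\lfloor|x_i|^p/b^p\rfloor\big\}.
$$
This number lies between $\min\{K,\|x\|_p^p/b^p-d\}$ and $\|x\|_p^p/b^p$. So for distinct $x,y\in\mathcal F$, the vector $v=J(x-y)$ satisfies the hypotheses of~\eqref{eq:profile} with $s=\|x-y\|_p$. Therefore $\sN(\d_{Jx}-\d_{Jy})\asymp\|x-y\|_p^\vartheta$ on $\mathcal F$.

All the constants are independent of $\mathcal F$ and $d$. Exhaust the finitely supported rational vectors of $\ell_p$ by finite sets, undo the rescalings, and take an ultraproduct of the resulting spaces (see~\cite{Hei80}). This gives a space of cotype $q$ and a bi-Lipschitz embedding into it of the $\vartheta$-snowflake of a dense subset of $\ell_p$. The embedding extends to $\ell_p$ by continuity.
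\end{proof}

\begin{thebibliography}{99}

\bibitem{Bou87}
J.~Bourgain.
Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms.
In \emph{Geometrical aspects of functional analysis (1985/86)}, Lecture Notes in Math. 1267, pages 157--167. Springer, 1987.

\bibitem{CWX26}
Q.~Cheng, Y.~Wang and B.~Xiang.
Sharp metric cotype inequalities for $L_1$ via nonlinear cut smoothing.
Preprint, arXiv:2609.08749, 2026.

\bibitem{Univ26}
\emph{A coarsely and uniformly universal Banach space with finite cotype}.
Preprint, arXiv:2612.09743, 2026.

\bibitem{DFJP74}
W.~J. Davis, T.~Figiel, W.~B. Johnson and A.~Pe{\l}czy\'nski.
Factoring weakly compact operators.
\emph{J. Funct. Anal.}, 17:311--327, 1974.

\bibitem{EMN19}
A.~Eskenazis, M.~Mendel and A.~Naor.
Nonpositive curvature is not coarsely universal.
\emph{Invent. Math.}, 217:833--886, 2019.

\bibitem{GMN11}
O.~Giladi, M.~Mendel and A.~Naor.
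Improved bounds in the metric cotype inequality for Banach spaces.
\emph{J. Funct. Anal.}, 260:164--194, 2011.

\bibitem{GNS12}
O.~Giladi, A.~Naor and G.~Schechtman.
Bourgain's discretization theorem.
\emph{Ann. Fac. Sci. Toulouse Math. (6)}, 21:817--837, 2012.

\bibitem{Hei01}
J.~Heinonen.
\emph{Lectures on analysis on metric spaces}.
Springer, 2001.

\bibitem{Hei80}
S.~Heinrich.
Ultraproducts in Banach space theory.
\emph{J. Reine Angew. Math.}, 313:72--104, 1980.

\bibitem{MP76}
B.~Maurey and G.~Pisier.
S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach.
\emph{Studia Math.}, 58:45--90, 1976.

\bibitem{MN08}
M.~Mendel and A.~Naor.
Metric cotype.
\emph{Ann. of Math. (2)}, 168:247--298, 2008.

\bibitem{Nao12}
A.~Naor.
An application of metric cotype to quasisymmetric embeddings.
In \emph{Metric and differential geometry}, Progr. Math. 297, pages 175--178. Birkh\"auser, 2012.

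\end{thebibliography}
\end{document}
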